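\documentclass{amsart}

\usepackage{amssymb,amsfonts,esint}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\title[Polynomial bounds on virtual abelianness]{Nonnegative Ricci curvature, Euclidean volume growth, and polynomial bounds on virtual abelianness}
\author{Claude}
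\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that an open $n$-manifold $M$ has nonnegative Ricci curvature and that its universal cover has Euclidean volume growth of constant at least $L$. We show that $\pi_1(M)$ has a normal abelian subgroup of index at most $C(n)L^{2-n}$. Nothing is assumed about the escape rate or about finite generation. We also construct examples with finite fundamental group in which every abelian subgroup has index at least $c(n)L^{-(n-13)/50}$. Thus the optimal bound is polynomial in $1/L$, with an exponent of order $n$.
\end{abstract}

\maketitle

By a theorem of Kapovitch--Wilking \cite{KW}, the fundamental group of an open $n$-manifold with $\Ric\ge0$ has a nilpotent subgroup of index at most $C(n)$. The analogous statement for abelian subgroups is false. Wei \cite{Wei} realized torsion-free nilpotent groups as fundamental groups of such manifolds. Bru\`e--Naber--Semola showed that the group may be infinitely generated \cite{BNS1}, and that even when it is finite, the dimension does not bound the least index of an abelian subgroup \cite{BNS2}.

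More can be said when the Riemannian universal cover $\widetilde M$ is large at infinity. One says that $\widetilde M$ has \textit{Euclidean volume growth of constant $L$} if
$$\lim_{R\to\infty}\frac{\vol B_R(\tilde p)}{\omega_nR^n}=L>0,$$
where $\omega_n$ is the volume of the Euclidean unit ball. In this case $\widetilde M$ is \textit{conic at infinity}: each asymptotic cone is a metric cone whose vertex is the base point \cite{CC96}. The \textit{escape rate} $E(M,p)\in[0,1/2]$ is the upper limit of the ratio between the radius and the length of long minimal representing loops at $p$. Under the hypothesis $E(M,p)\ne1/2$, which forces finite generation, Pan \cite[Theorem A]{Pan24} proved two statements:\\
(1) if $\widetilde M$ is conic at infinity, then $\pi_1(M)$ is virtually abelian;\\
(2) if $\widetilde M$ has Euclidean volume growth of constant at least $L$, then $\pi_1(M)$ has an abelian subgroup of index at most some $C(n,L)$.

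The constant in (2) comes from a compactness argument \cite{Pan19}, which does not say how it depends on $L$. This paper determines the dependence, up to an absolute factor in the exponent. Throughout, $n\ge2$.

\begin{thmA}
Let $M$ be an open $n$-manifold with $\Ric\ge0$. If $\widetilde M$ has Euclidean volume growth of constant at least $L$, then $\pi_1(M)$ has a normal abelian subgroup of index at most
$$C(n)\,L^{2-n}.$$
\end{thmA}

\begin{thmB}
For $n\ge14$ and $L\in(0,1]$, there is an open $n$-manifold $M$ with $\Ric\ge0$ and finite fundamental group such that $\widetilde M$ has Euclidean volume growth of constant at least $L$, and every abelian subgroup of $\pi_1(M)$ has index at least
$$c(n)\,L^{-(n-13)/50}.$$
Here $c(n)>0$.
\end{thmB}

Theorem A makes no assumption on the escape rate, and it covers infinitely generated groups. The manifolds in Theorem B have escape rate zero, so they also bound the constant in (2) from below.

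One step in the proof of Theorem A works for collapsed cones. It shows that in (1), a condition on dimensions can be used in place of the condition on the escape rate.

\begin{thmC}
Let $M$ be an open $n$-manifold with $\Ric\ge0$. If $\widetilde M$ is conic at infinity and all of its asymptotic cones have the same rectifiable dimension, then every finitely generated subgroup of $\pi_1(M)$ is virtually abelian.
\end{thmC}

The closest results since \cite{Pan24} concern low dimensions. For $\widetilde M$ of Euclidean volume growth, Huang--Huang \cite{HH} proved finite generation and a universal index bound when $n=4$; their bound is better than ours in that dimension. Huang \cite{H} proved finite generation and virtual abelianness when $n=5$, and an index bound $C(n,L)$ when $n=6$. A preprint of Chen \cite{Chen} asserts finite generation and virtual abelianness whenever $\widetilde M$ is conic at infinity, without an index bound. The later paper \cite{H} regards finite generation as open, and we do not use \cite{Chen}. We know of no earlier bound with an explicit rate in $L$ for general $n$.

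Here is the plan for Theorem A. Two estimates hold on a large ball, rescaled to have radius $1$. First, most points are noncollapsed at scale $c(n)L$, so there are no small subgroups at that scale (Section \ref{sec_small}). Second, the displacement of an isometry changes by a bounded factor along the interior of a geodesic that minimizes between orbits (Section \ref{sec_disp}). The second estimate is in the spirit of the rescaling theorem of \cite{KW}; we derive it from the H\"older continuity theorem of Colding--Naber \cite{CN}. Let $N$ be a finitely generated nilpotent subgroup of $\pi_1(M)$. Theorem C shows that its center has finite index. The two estimates then give a point $x$ such that every element of $N$ moving $x$ by less than $c(n)L$ is central. A packing argument bounds the index of the center.

The examples in Theorem B are built from finite Heisenberg groups acting on circle bundles with singularities, an idea taken from \cite{BNS2}. To obtain an exponent that grows with $n$, we use Heisenberg groups of large rank while collapsing only five directions.

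We do not determine the exact exponent, and we have not optimized the number $50$. Let $J(n,L)$ be the best possible index bound under the hypotheses of Theorem A.

\begin{quest}
Does $\log J(n,L)/\log(1/L)$ converge as $L\to0$, and to what limit?
\end{quest}

Section \ref{sec_pre} collects the results that we quote. After the two estimates in Sections \ref{sec_small} and \ref{sec_disp}, we prove Theorem C in Section \ref{sec_abel}, Theorem A in Section \ref{sec_index}, and Theorem B in Section \ref{sec_ex}.

\tableofcontents

\section{Preliminaries}\label{sec_pre}

\subsection{Comparison geometry}

Let $X$ be an open $n$-manifold with $\Ric\ge0$. We freely use volume comparison, the weak $(1,1)$ maximal inequality, and the Neumann and Dirichlet Poincar\'e inequalities on balls. Their constants depend only on $n$. We also use the following form of volume comparison, valid on any complete $n$-manifold with $\Ric\ge0$. If $A_t$ is the set of points $\gamma(t)$, where $\gamma:[0,1]\to X$ runs over the minimal geodesics from a fixed point to a set $A$, then
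\begin{equation}\label{contract}
\vol A_t\ge t^n\vol A.
\end{equation}

\begin{thm}[\cite{CC96,Col}]\label{split}
There are $\delta_0(n),v_0(n)>0$ with the following property. If $u:B_s(x)\to\R^n$ is harmonic and
$$\fint_{B_s(x)}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\le\delta_0\quad\text{for all }i,j,$$
then $\vol B_s(x)\ge v_0s^n$.
\end{thm}

This combines the almost splitting theorem, in the form \cite[Theorem 4.11]{CJN}, with volume convergence. The Hessian bound required of a splitting map follows on a smaller ball from Bochner's formula.

\begin{thm}[{\cite[Theorem 1.1]{CN}}]\label{holder}
Given $n$ and $\delta\in(0,1/2)$, there are $C,r_0,\alpha>0$ with the following property. If $\gamma:[0,1]\to X$ is a minimal geodesic of length $1$ in a complete $n$-manifold with $\Ric\ge0$, then
$$d_{GH}\big(B_r(\gamma(s)),B_r(\gamma(t))\big)\le Cr|s-t|^\alpha$$
for all $s,t\in[\delta,1-\delta]$ and $r\le r_0$.
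\end{thm}

The next lemma is the Lewy--Stampacchia inequality for the double obstacle problem. See \cite{GM}, where it is applied to Kantorovich potentials much as we apply it below.

\begin{lem}\label{obstacle}
Let $U\subset X$ be a smooth bounded domain, and let $f_-\le f_+$ be Lipschitz functions on $\overline U$. Suppose that $\Delta f_-\ge-\Lambda$ and $\Delta f_+\le\Lambda$ weakly, where $\Lambda>0$. Then there is $\psi\in H^1(U)$ with $f_-\le\psi\le f_+$ and $|\Delta\psi|\le\Lambda$.
\end{lem}

\subsection{Isometry groups and metric cones}

For an isometry $g$ of a pointed space $(Y,y)$, put
$$d_g(x)=d(gx,x),\qquad D_r(g)=r^{-1}\sup_{B_r(y)}d_g.$$
Then $d_{gh}\le d_g+d_h$, $d_{g^{-1}}=d_g$, and $d_{h^{-1}gh}(x)=d_g(hx)$.

\begin{thm}\label{nss}
(1) \cite[Theorem 0.8]{PR} Given $n$ and $v>0$, there is $\delta_1>0$ with the following property. If $\vol B_s(x)\ge vs^n$, then the only group of isometries of $X$ whose elements all satisfy $d_g\le\delta_1s$ on $B_s(x)$ is the trivial group.\\
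(2) \cite[Theorem 93]{SZ} Let pointed $\mathrm{RCD}(0,n)$ spaces $Y_i$ converge to $Y$ in the pointed measured Gromov--Hausdorff sense, all with the same rectifiable dimension. Let $W_i$ be groups of measure-preserving isometries of $Y_i$ with $\sup_{W_i}D_r\to0$ for every $r>0$. Then $W_i$ is trivial for large $i$.
\end{thm}

For a group $\Gamma$ of deck transformations of $\widetilde M$, let $\Omega(\widetilde M,\Gamma)$ be the set of equivariant limits $(Y,y,G)$ of $(r_i^{-1}\widetilde M,\tilde p,\Gamma)$ with $r_i\to\infty$. This set is compact. Each $Y$ carries a renormalized limit measure, which is $\mathrm{RCD}(0,n)$ and is preserved by $G$. The rectifiable dimension of $Y$ is the integer $k$ such that the tangent cone is $\R^k$ almost everywhere \cite{CN}. It equals $n$ when $\widetilde M$ has Euclidean volume growth.

If $Y$ is a metric cone with vertex $y$, the splitting theorem gives $Y=\R^l\times Y'$, where $Y'$ is a cone without lines. An isometry has the form $g=(A,v,\alpha)$, where $A\in O(l)$, $v\in\R^l$, and $\alpha$ fixes the vertex of $Y'$. The map $g\mapsto g^\circ=(A,0,\alpha)$ is a homomorphism, and $D_r(g^\circ)$ is independent of $r$. Hence
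\begin{equation}\label{rotpart}
|v|=d_g(y),\qquad |D_r(g)-D_1(g^\circ)|\le |v|/r.
\end{equation}

\begin{lem}[{\cite[Lemma 1.4]{Pan24}}]\label{conegroup}
The center of a closed nilpotent group $G$ of isometries of such a cone has finite index. In particular, $[G,G]$ is finite by Schur's theorem.
\end{lem}

\begin{thm}[\cite{KW}]\label{KWthm}
If an open $n$-manifold with $\Ric\ge0$ has a finitely generated fundamental group, then this group has a normal nilpotent subgroup of index at most $C(n)$ and nilpotency length at most $n$.
\end{thm}

\section{Small subgroups at the scale of the volume}\label{sec_small}

In this section and the next, $X$ is an open $n$-manifold with $\Ric\ge0$ and $p\in X$. We write $B=B_1(p)$ and $V=\vol B$, and we let $\PP$ be the normalized volume measure on $B$.

\begin{prop}\label{noncollapse}
For $\eta\in(0,1)$, there are $c=c(n,\eta)>0$ and a subset of $B$ of probability at least $1-\eta$ whose points $x$ satisfy
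$$\vol B_s(x)\ge v_0s^n\quad\text{for all }0<s\le cV.$$
\end{prop}

\begin{proof}
Fix $\delta\in(0,1/2)$, to be chosen in terms of $n$ and $\eta$. Constants $C$ depend on $n$, $\eta$ and $\delta$. For $y\in B$, let $E_y$ be the set of points $\gamma(1-\delta)$, where $\gamma:[0,1]\to X$ is a minimal geodesic from $y$ to a point of $B_2(y)$. Since $B\subset B_2(y)\subset B_3(p)$, inequality \eqref{contract} gives
$$\PP(B\setminus E_y)\le3^nn\delta.$$

\textbf{Claim 1:} For each $y\in B$, there is a $C^1$ function $\psi_y$ on $B_2(p)$ such that
$$|\Delta\psi_y|\le C,\qquad \fint_{B_2(p)}|\Hess\psi_y|^2\le C,\qquad \nabla\psi_y(x)=-\exp_x^{-1}y\ \text{ for }x\in B\cap E_y.$$

Put
$$f_+(x)=\frac{d(x,y)^2}{2},\qquad f_-(x)=\frac{1-\delta}{2}\sup_{z\in B_2(y)}\Big(d(y,z)^2-\frac{d(x,z)^2}{\delta}\Big).$$
We have $d(y,z)^2\le d(y,x)^2/(1-\delta)+d(x,z)^2/\delta$, with equality when $x$ divides a minimal geodesic from $y$ to $z$ in the ratio $(1-\delta):\delta$. Thus $f_-\le f_+$, with equality on $E_y$. Laplacian comparison gives $\Delta f_+\le n$ and $\Delta f_-\ge-n/\delta$. Apply Lemma \ref{obstacle} on a domain containing $B_4(p)$, and call the result $\psi_y$.

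On $B_4(p)$ we have $|\psi_y|+|\Delta\psi_y|\le C$. By elliptic regularity, $\psi_y$ is locally in $C^1\cap W^{2,2}$. Caccioppoli's inequality bounds the average of $|\nabla\psi_y|^2$ on $B_3(p)$. The integrated Bochner formula, with a Lipschitz cutoff, then gives the Hessian bound. A point of $B\cap E_y$ is not a cut point of $y$, and $f_+-\psi_y$ attains its minimum there. This gives the formula for the gradient.

\textbf{Claim 2:} There are $y_1,\dots,y_n\in B$ and a set of probability at least $1-C(n)\delta$ whose points $x$ lie in every $E_{y_i}$ and satisfy
$$\Big|\sum_i a_i\exp_x^{-1}y_i\Big|\ge\delta V\max_i|a_i|\quad\text{for all }a\in\R^n.$$

Fix $x\in B$ and a linear hyperplane in $T_xX$. The vectors of length at most $2$ within distance $\delta V$ of the hyperplane fill a volume at most $C(n)\delta V$. The Jacobian of $\exp_x$ is at most $1$ before the cut locus. So for random $y\in B$, the vector $\exp_x^{-1}y$ lies in this slab with probability at most $C(n)\delta$.

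Now choose $x,y_1,\dots,y_n$ independently in $B$. With probability at least $1-C(n)\delta$, the point $x$ lies in every $E_{y_i}$, and each $\exp_x^{-1}y_i$ has distance at least $\delta V$ from the span of the others. Claim 2 follows from Fubini's theorem.

Choose $\delta$ so that the exceptional probability in Claim 2 is at most $\eta/2$. By Claim 1 and the maximal inequality, after discarding another set of probability $\eta/2$, we may assume that
$$\fint_{B_s(x)}\sum_i|\Hess\psi_{y_i}|^2\le C\quad\text{for all }s\le1.$$
Fix a remaining point $x$. Take linear combinations $u_1,\dots,u_n$ of the $\psi_{y_i}$ whose gradients at $x$ are orthonormal. By Claim 2, their coefficients are at most $1/(\delta V)$ in absolute value. Therefore
$$|\Delta u_i|\le C/V,\qquad \fint_{B_s(x)}|\Hess u_i|^2\le C/V^2.$$

For a unit vector $a\in\R^n$, the function $\varphi=|\nabla(a\cdot u)|$ is continuous. It satisfies $\varphi(x)=1$ and $|\nabla\varphi|\le|\Hess(a\cdot u)|$. Apply the Poincar\'e inequality on the balls $B_{2^{-j}s}(x)$ and sum over $j\ge0$. This gives
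$$\fint_{B_s(x)}|\varphi-1|^2\le Cs^2/V^2.$$
By polarization, for $s\le\min\{V,1\}$,
$$\fint_{B_s(x)}|\langle\nabla u_i,\nabla u_j\rangle-\delta_{ij}|\le Cs/V.$$

Let $u_i'$ be the harmonic function on $B_s(x)$ with the boundary values of $u_i$. The Dirichlet Poincar\'e inequality and the bound on $\Delta u_i$ give
$$\fint_{B_s(x)}|\nabla(u_i-u_i')|^2\le Cs^2/V^2.$$
Hence Theorem \ref{split} applies to $u'$ when $s\le cV$ and $c$ is small.
\end{proof}

\begin{defn}
A set $S$ of isometries of $X$ is \textit{$(\epsilon,\eta)$-small} if
$$\PP\{x:\ d_g(x)\le\epsilon\text{ for some }g\in S\}\ge1-\eta.$$
An isometry $g$ is $(\epsilon,\eta)$-small if the set $\{g\}$ is.
\end{defn}

\begin{cor}\label{linear_nss}
There are $c_0(n),\eta_0(n)\in(0,1)$ with the following property. If every element of a finite group $W$ of isometries of $X$ is $(c_0V,\eta_0)$-small, then $W$ is trivial.
\end{cor}

\begin{proof}
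Suppose that more than half of the elements of $W$ move $x$ by at most $c_0V$. Then every element is a product of two of these. So by Markov's inequality, the set
$$A=\{x\in B:\ d_g(x)\le2c_0V\text{ for all }g\in W\}$$
has probability at least $1-2\eta_0$.

Take $\delta_1\le1$ from Theorem \ref{nss}(1) with $v=v_0$, and put $\kappa=\delta_1/3$. Let $s=cV\le1/4$, where $c=c(n)$ is small enough for Proposition \ref{noncollapse} with $\eta=2^{-n-1}$. Consider the points $x\in B_{1/2}(p)$ such that $B\setminus A$ fills a fraction at least $(\kappa/3)^n$ of $B_{2s}(x)$. By the maximal inequality, they have probability less than $2^{-n-1}$ if $\eta_0$ is small. Since $\PP(B_{1/2}(p))\ge2^{-n}$, some other point $x\in B_{1/2}(p)$ satisfies $\vol B_s(x)\ge v_0s^n$.

By volume comparison, $B_{\kappa s}(y)$ meets $A$ for every $y\in B_s(x)$. If $2c_0\le\kappa c$, it follows that $d_g\le3\kappa s$ on $B_s(x)$ for all $g\in W$. Theorem \ref{nss}(1) finishes the proof.
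\end{proof}

\begin{rem}
The linear dependence on $V$ is optimal in both statements. To see this, take $X=\R^{n-1}\times S^1$ with a short circle.
\end{rem}

\section{Displacement along geodesics}\label{sec_disp}

\begin{lem}\label{transport}
Let $g$ be an isometry of $X$. Let $\gamma:[0,1]\to X$ be a geodesic whose length is at most $d(\gamma(0),g^j\gamma(1))$ for every $j\in\Z$. Then for $\delta\in(0,1/2)$ and $s,t\in[\delta,1-\delta]$,
$$d_g(\gamma(t))\le C(n,\delta)\,d_g(\gamma(s)).$$
\end{lem}

\begin{proof}
We may assume that $\gamma$ has length $1$. For $\tau>0$, let $X_\tau$ be the quotient of $X\times\R$ by the isometry $(x,a)\mapsto(gx,a+\tau)$. It is a complete $(n+1)$-manifold with $\Ric\ge0$. The geodesic $\gamma\times\{0\}$ is minimal, and so is its image in $X_\tau$. Let $A_x$ be the closed ball of radius $\tau/2$ about $(x,0)$, and let $A_x'$ be its image, which is a closed ball in $X_\tau$.

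\textbf{Claim 1:} If $d_g(x)\ge2\tau$, then $A_x$ and $A_x'$ are isometric. Indeed, every nontrivial deck transformation moves $(x,0)$ by at least $2\tau$, so the projection preserves distances on $A_x$.

\textbf{Claim 2:} If $d_g(x)\le\tau/2$, then $d_{GH}(A_x,A_x')\ge\kappa\tau$ for some $\kappa=\kappa(n)>0$.

The projection $A_x\to A_x'$ is onto and $1$-Lipschitz. It maps the points $(x,\pm\tau/2)$, which have distance $\tau$, to points at distance at most $\tau/2$. If there were no such $\kappa$, rescaling and Gromov's compactness theorem would give a surjective $1$-Lipschitz self-map of a compact metric space that is not an isometry. No such map exists \cite[Theorem 1.6.15]{BBI}.

Apply Theorem \ref{holder} in both $X\times\R$ and $X_\tau$. We obtain $\sigma=\sigma(n,\delta)\in(0,r_0]$ with the following property. If $|s-t|\le\sigma$ and $\tau\le2r_0$, then the conclusions of Claim 2 at $\gamma(s)$ and of Claim 1 at $\gamma(t)$ cannot both hold.

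Suppose that $|s-t|\le\sigma$. If $d_g(\gamma(s))<r_0$, we let $\tau$ decrease to $2d_g(\gamma(s))$ and obtain
$$d_g(\gamma(t))\le4d_g(\gamma(s)).$$
If $d_g(\gamma(s))\ge r_0$, the same bound follows from the triangle inequality. Iterating at most $\lceil1/\sigma\rceil$ times proves the lemma.
\end{proof}

\begin{prop}\label{typical}
For $\eta\in(0,1)$, there is $K=K(n,\eta)\ge1$ with the following property. Let $H$ act freely and properly discontinuously by isometries on $X$. Then there is a set $T_H\subset B$ with $\PP(T_H)\ge1-\eta$ such that, for each $x\in T_H$, the following holds for all $y$ in a set of probability at least $1-\eta$: there is $h\in H$ with
$$K^{-1}d_g(x)\le d_{h^{-1}gh}(y)\le Kd_g(x)\quad\text{for all }g\in H.$$
\end{prop}

\begin{proof}
Let $\bar p$ and $\bar B=B_1(\bar p)$ be the images of $p$ and $B$ in $X/H$. Call a pair of points \textit{good} if it equals $(\gamma(\delta),\gamma(1-\delta))$ for a minimal geodesic $\gamma:[0,1]\to X/H$ with endpoints in $\bar B$.

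Start with $(a,b)\in\bar B\times\bar B$. Contract $b$ towards $a$ by the factor $1-\delta$. Then contract $a$ towards the new point by the factor $(1-2\delta)/(1-\delta)$. The result is a good pair. By \eqref{contract} and Fubini's theorem, the good pairs have measure at least $(1-2\delta)^n(\vol\bar B)^2$. They all lie in $B_{1+2\delta}(\bar p)^2$. Thus the pairs in $\bar B\times\bar B$ that are not good form a fraction at most
$$(1+2\delta)^{2n}-(1-2\delta)^n\le C(n)\delta.$$

Let $\nu$ be the number of $h\in H$ with $d_h(p)<2$. Each orbit meets $B$ in at most $\nu$ points. Translating the part of the Dirichlet domain inside $B$ by these elements gives
$$\nu\vol\bar B\le\vol B_3(p)\le3^nV.$$
So the pushforward of $\PP$ is at most $3^n$ times the normalized measure on $\bar B$. Choose $\delta=\delta(n,\eta)$ such that a random pair in $B\times B$ has a good image with probability at least $1-\eta^2$. Let $T_H$ be the set of $x$ for which $(x,y)$ has a good image with probability at least $1-\eta$. Then $\PP(T_H)\ge1-\eta$.

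If $(x,y)$ has a good image, lift the corresponding geodesic so that $\gamma(\delta)=x$. Then $\gamma(1-\delta)=hy$ for some $h\in H$. The lift satisfies the hypothesis of Lemma \ref{transport} for every $g\in H$. Since $d_g(hy)=d_{h^{-1}gh}(y)$, the result follows.
\end{proof}

\section{Metric cones and virtual abelianness}\label{sec_abel}

Throughout this section, $M$ satisfies the hypotheses of Theorem C and $\Gamma=\pi_1(M)$.

\begin{lem}\label{cone_nss}
There is $\epsilon\in(0,1/4)$ such that, for every $(Y,y,G)\in\Omega(\widetilde M,\Gamma)$, the only subgroup of $G$ on which $D_1\le2\epsilon$ is the trivial one.
\end{lem}

\begin{proof}
Otherwise there are $(Y_i,y_i,G_i)\in\Omega(\widetilde M,\Gamma)$ and nontrivial subgroups $W_i\subset G_i$ with $\sup_{W_i}D_1\to0$. By \eqref{rotpart}, $\sup_{W_i}D_r\to0$ for every $r$. With their limit measures, the $Y_i$ subconverge to another asymptotic cone. It has the same rectifiable dimension, contradicting Theorem \ref{nss}(2).
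\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that some finitely generated subgroup of $\Gamma$ is not virtually abelian. By Theorem \ref{KWthm}, applied to the corresponding cover, it contains a nonabelian torsion-free nilpotent group. Take $b$ in the second center of this group but not in its center, and take $a$ not commuting with $b$. Then $z=[a,b]$ has infinite order and commutes with $a$ and $b$. Hence $[a^s,b^t]=z^{st}$.

\textbf{Claim 1:} After replacing $a$ by a power, we have $D_r(z)\to0$ as $r\to\infty$.

Along any sequence of scales, $a,b,z$ subconverge to isometries $\bar a,\bar b,\bar z$ fixing the vertex $y$. Isometries fixing $y$ preserve $B_1(y)$, so $D_1$ is invariant under conjugation among them. Apply the pigeonhole principle to their action on an $\epsilon/10$-net in $B_1(y)$. We obtain $q=q(n,\epsilon)$ and $1\le e\le q$ with $D_1(\bar a^e)\le\epsilon$. Then
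$$D_1(\bar z^{et})=D_1([\bar a^e,\bar b^t])\le2\epsilon\quad\text{for all }t\in\Z.$$
Lemma \ref{cone_nss} gives $\bar z^e=\mathrm{id}$. So it suffices to replace $a$ by $a^{q!}$.

Let $m(r)$ be the least positive integer with $D_r(z^{m(r)})>\epsilon$. It exists because $z$ has infinite order.

\textbf{Claim 2:} $m(r)>r^2$ for all large $r$.

Suppose that $m(r_i)\le r_i^2$ with $r_i\to\infty$. Pass to a limit $(Y,y,G)$ for the nilpotent group $\langle a,b\rangle$. By Claim 1 and the subadditivity of $D_r$, for each $\tau\in(0,\epsilon)$ there are integers $0\le m_i\le m(r_i)$ with $D_{r_i}(z^{m_i})\to\tau$. Put $q_i=\lceil r_i\rceil$, and write $m_i=s_iq_i+t_i$ with $0\le s_i,t_i\le q_i$. Then
$$z^{m_i}=[a^{s_i},b^{q_i}]\,[a^{t_i},b].$$
Each entry moves $\tilde p$ by $O(r_i)$, so it subconverges to an element of $G$. Thus $D_1$ takes every value in $(0,\epsilon)$ on $[G,G]$. This contradicts Lemma \ref{conegroup}.

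\textbf{Claim 3:} There is an integer $j\ge2$ with $m(jr)\le j^{3/2}m(r)$ for all large $r$.

Suppose not. For each $j$, choose $r_i\to\infty$ violating the inequality, and let $g_j$ be a limit of $z^{m(r_i)}$ at the scales $r_i$. By Claim 1 and the definition of $m$,
$$D_1(g_j)=\epsilon,\qquad D_j(g_j^s)\le\epsilon\quad\text{for integers }0\le s\le j^{3/2}.$$
Write $g_j=(A_j,v_j,\alpha_j)$. For these $s$, \eqref{rotpart} gives $D_1((g_j^s)^\circ)\le2\epsilon$. In particular, $\|A_j^s-I\|\le1/2$. The translation part of $g_j^s$ therefore satisfies
$$\epsilon j\ge|v_j+A_jv_j+\dots+A_j^{s-1}v_j|\ge s|v_j|/2.$$
Taking $s=\lfloor j^{3/2}\rfloor$ shows that $v_j\to0$. Also $D_1(g_j^s)\le2\epsilon+s|v_j|$. By the compactness of $\Omega(\widetilde M,\Gamma)$, the $g_j$ subconverge to an element $g$ with $D_1(g)=\epsilon$ and $D_1(g^s)\le2\epsilon$ for all $s\in\Z$. This contradicts Lemma \ref{cone_nss}.

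Along the scales $r=j^i$, Claim 3 gives $m(r)=O(r^{3/2})$. This contradicts Claim 2.
\end{proof}

\begin{cor}\label{finite_center}
The center of every finitely generated nilpotent subgroup $N$ of $\Gamma$ has finite index.
\end{cor}

\begin{proof}
The quotient of $N$ by its finite torsion subgroup is torsion-free, nilpotent and virtually abelian, so it is abelian. Thus $[N,N]$ is finite. Each of the finitely many generators then has a centralizer of finite index.
\end{proof}

\section{The polynomial index bound}\label{sec_index}

\begin{thm}\label{center_bound}
Let $M$ be as in Theorem A. Let $N\subset\pi_1(M)$ be finitely generated and nilpotent of length at most $n$. Then
$$[N:Z(N)]\le C(n)L^{2-n}.$$
\end{thm}

\begin{proof}
Increasing $L$ only strengthens the conclusion, so we take $L$ to be the exact volume growth constant. Let $\eta=3^{-n}\eta_0$, and let $K=K(n,\eta)$ be as in Proposition \ref{typical}. Put $\epsilon_0=2^{-n}c_0\omega_nL$. Fix $\rho=c(n)L\le1/4$, small enough that
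$$2\rho\,(2K^{n+2})^n\le\epsilon_0$$
and that Proposition \ref{noncollapse}, for this $\eta$, applies with $s=\rho$ whenever $V\ge\omega_nL$.

By Corollary \ref{finite_center}, $Z(N)$ has finitely many cosets. Choose representatives $h_1,\dots,h_J$. Let $X=r^{-1}\widetilde M$, with base point $p$, and use the notation of Sections \ref{sec_small} and \ref{sec_disp}. Then $V\ge\omega_nL$. As $r\to\infty$, we have $d_{h_i}(p)\to0$, and $\vol B_s(p)\to\omega_nLs^n$ uniformly for $s\le2$. So we can fix $r$ such that
\begin{equation}\label{reps}
d_{h_i}(p)\le\rho,\qquad \PP(B\setminus h_iB)\le\eta\quad\text{for all }i,
\end{equation}
and
\begin{equation}\label{annulus}
\vol\{y:\ |d(p,y)-t|\le2\rho\}\le C(n)L\rho\quad\text{for all }t\in[0,1].
\end{equation}

\textbf{Claim 1:} Every $(\epsilon_0,\eta)$-small element $g\in N$ is central.

Conjugation by any element of $N$ agrees with conjugation by some $h_i$. By \eqref{reps}, each conjugate of an $(\epsilon,\eta')$-small element is $(\epsilon,\eta'+\eta)$-small. It follows that any $i$-fold iterated commutator of $g$ with elements of $N$ is $(2^i\epsilon_0,3^i\eta)$-small. For $i\le n$, it is therefore $(c_0V,\eta_0)$-small.

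Suppose that $g$ is not central. Taking at most $n-2$ commutators, we reach an element $g'$ of the second center that is not central. The map $h\mapsto[g',h]$ is a homomorphism that factors through $N/Z(N)$. Its image is a nontrivial finite group of $(c_0V,\eta_0)$-small elements. This contradicts Corollary \ref{linear_nss}.

Write $N_1=N$ and $N_{j+1}=[N_j,N]$, so that $N_{n+1}$ is trivial.

\textbf{Claim 2:} An $(\epsilon,\eta)$-small coset $gN_j$ contains a $(K^n\epsilon,\eta)$-small element.

Apply Proposition \ref{typical} to $H=\langle g\rangle N_j$. Since $2\eta<1$, there are $x\in T_H$ and $g'\in gN_j$ with $d_{g'}(x)\le\epsilon$. Because $H=\langle g'\rangle N_j$, all conjugates of $g'$ in $H$ lie in $g'N_{j+1}$. Hence the coset $g'N_{j+1}\subset gN_j$ is $(K\epsilon,\eta)$-small. After at most $n$ repetitions, we reach a single element.

\textbf{Claim 3:} If $x\in T_N$ and $d_g(x)\le2\rho$, then $g$ is central.

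Suppose that $g\in N_j$ and $d_g(x)\le\epsilon$, where $K^{n+1}\epsilon\le\epsilon_0$. All conjugates of $g$ lie in $gN_{j+1}$. Since $x\in T_N$, this coset is $(K\epsilon,\eta)$-small. By Claim 2, it contains a $(K^{n+1}\epsilon,\eta)$-small element $a$. By Claim 1, $a$ is central.

Choose a point $y$ with $d_a(y)\le K^{n+1}\epsilon$ for which the conclusion of Proposition \ref{typical} holds at $(x,y)$, with $H=N$. Since $a$ is central, we get $d_a(x)\le K^{n+2}\epsilon$. Thus
$$a^{-1}g\in N_{j+1},\qquad d_{a^{-1}g}(x)\le2K^{n+2}\epsilon.$$
Start with $j=1$ and $\epsilon=2\rho$. By the choice of $\rho$, we can carry out this step $n$ times. This writes $g$ as a product of central elements and proves Claim 3.

By Proposition \ref{noncollapse}, there is $x\in T_N$ with $\vol B_\rho(x)\ge v_0\rho^n$. By Claim 3, the balls $B_\rho(h_ix)$ are disjoint. By \eqref{reps}, they lie in the annulus \eqref{annulus} with $t=d(p,x)$. Therefore
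$$Jv_0\rho^n\le C(n)L\rho.$$
Since $\rho=c(n)L$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\Gamma\subset\pi_1(M)$ be finitely generated. Theorem \ref{KWthm}, applied to $\widetilde M/\Gamma$, gives a normal nilpotent subgroup $N$ of index at most $C(n)$ and length at most $n$. Its center is normal in $\Gamma$. By Theorem \ref{center_bound}, the center has index at most $J_0=C'(n)L^{2-n}$ in $\Gamma$.

Now exhaust $\pi_1(M)$ by finitely generated subgroups $\Gamma_1\subset\Gamma_2\subset\cdots$. Each $\Gamma_i$ has a finite nonempty set of normal abelian subgroups of index at most $J_0$. Intersection with $\Gamma_i$ maps the set for $\Gamma_{i+1}$ into the set for $\Gamma_i$. By K\"onig's lemma, we can choose such subgroups with $A_i=A_{i+1}\cap\Gamma_i$. Their union is a normal abelian subgroup of $\pi_1(M)$ of index at most $J_0$.
\end{proof}

\section{Examples with large index}\label{sec_ex}

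Fix $m\ge1$. Let $F_k$ be the Heisenberg group of order $k^{2m+1}$ over $\Z/k$. Its center is $\Z/k$, and the commutator induces the standard symplectic pairing on the quotient $(\Z/k)^{2m}$. The image of an abelian subgroup is isotropic, so it has order at most $k^m$. Hence every abelian subgroup of $F_k$ has index at least $k^m$.

In this section $k$ is large, and the positive constants $c,C$ do not depend on $k$. The first two subsections prove the following.

\begin{prop}\label{closed_ex}
There is a closed connected manifold $P_k$ of dimension $2m+9$, with a free isometric action of $F_k$, such that $\Ric\ge c$ and $\vol P_k\ge ck^{-25}$.
\end{prop}

\subsection{A circle bundle with Heisenberg symmetry}

The connected sum of $2m$ copies of $\mathbb{CP}^2$ has a metric with $\Ric>0$ \cite{Per}. It contains $2m$ disjoint projective lines, whose Poincar\'e duals form a basis of its second integral cohomology. Let $Q$ be the principal $T^{2m}$-bundle with these Chern classes. It is simply connected and has dimension $2m+4$. By \cite{GPT}, a principal torus bundle over a closed manifold with $\Ric>0$ has an invariant metric with $\Ric>0$, provided its total space has finite fundamental group. Fix such a metric $g_Q$.

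Each of the $2m$ associated line bundles has a section that vanishes transversally, exactly on the corresponding line. These sections give functions
$$z_1,w_1,\dots,z_m,w_m:Q\to\mathbb C$$
that have $0$ as a regular value and have \textit{pairwise disjoint} zero sets. Each circle factor of $T^{2m}$ rotates one of the functions and fixes the others. Away from the zero sets, the angles $\theta_i=\arg z_i$ and $\varphi_i=\arg w_i$ define an equivariant map to $T^{2m}$. Put
$$\Sigma=\bigcup_i\big(\{z_i=0,\ w_i^k>0\}\cup\{w_i=0,\ z_i^k>0\}\big),$$
$$\rho=d(\cdot,\Sigma),\qquad \hat\rho=\min\{\rho,1/k\}.$$
The set $\Sigma$ consists of translates of $2m$ fixed closed submanifolds of codimension $3$. Their mutual distances are at least $c/k$.

\begin{lem}\label{bundle}
There is a principal circle bundle $E\to Q\setminus\Sigma$ with a connection and a connection-preserving action of $F_k$. The center acts by the rotations through multiples of $2\pi/k$. The quotient $(\Z/k)^{2m}$ acts on $Q$ as the $k$-torsion subgroup of $T^{2m}$. The curvature $\Phi$ satisfies
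$$|\Phi|\le C\hat\rho^{-2},\qquad|\nabla\Phi|\le C\hat\rho^{-3}.$$
\end{lem}

\begin{proof}
On $\R^{2m}\times\R/2\pi\Z$, with coordinates $(\theta,\varphi,\psi)$, consider
$$\omega_0=d\psi+\frac{k}{2\pi}\sum_i\varphi_i\,d\theta_i.$$
This form is preserved by the maps
$$a_i:\theta_i\mapsto\theta_i+2\pi/k,\qquad b_i:(\varphi_i,\psi)\mapsto(\varphi_i+2\pi/k,\psi-\theta_i).$$
The commutator of $a_i$ and $b_i$ rotates $\psi$ by $\pm2\pi/k$, and all other pairs commute. Dividing by the central elements $a_i^k,b_i^k$ gives a circle bundle over $T^{2m}$, with connection $\omega_0$ and an action of $F_k$. Pull it back to the complement of the zero sets in $Q$.

Choose a smooth function $\beta$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Choose a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $0<\tau\le1$ and $|t-2\pi j|\le\pi$ with $j\in\Z$, set
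$$S(\tau,t)=j-1+\beta\Big(\frac{t-2\pi j}{\tau}\Big),\qquad s(\tau,t)=\chi(\tau)\Big(S(\tau,t)-\frac{t}{2\pi}\Big).$$
Extend $s$ by zero to $\tau\ge1$. It is smooth and $2\pi$-periodic in $t$. Hence
$$\omega=\omega_0+\sum_i\big(s(k|z_i|,k\varphi_i)\,d\theta_i-s(k|w_i|,k\theta_i)\,d\varphi_i\big)$$
is an $F_k$-invariant connection.

Near a point of $\{z_i=0\}\setminus\Sigma$, lift all angles other than $\theta_i$ to real-valued functions. There $\omega$ is the sum of $d\psi+S\,d\theta_i$ and a form that is smooth across $\{z_i=0\}$, and $S$ is a constant integer. Using $\psi+S\theta_i$ as the fiber coordinate extends the bundle and the connection across the zero set. The same works near $\{w_i=0\}\setminus\Sigma$, starting from the fiber coordinate $\psi+k\theta_i\varphi_i/2\pi$.

In these charts, the transition maps and the elements of $F_k$ are given by circle-valued functions defined off a submanifold of codimension $2$. They preserve $\omega$, so their differentials extend smoothly. Hence the functions extend smoothly too.

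It remains to estimate $\Phi=d\omega$. Where all $|z_i|,|w_i|\ge1/k$, we have $|\Phi|\le Ck^2$ and $|\nabla\Phi|\le Ck^3$. Near $\{z_i=0\}$, the terms with index different from $i$ are $O(k)$, as are their derivatives. The remaining term is the pullback by $k(z_i,\varphi_i)$ of a fixed periodic $2$-form on $\mathbb C\times\R$. That form is smooth away from $\{0\}\times2\pi\Z$, and it is dilation invariant near each of these points. Since $(z_i,\varphi_i)$ is a fixed submersion near $\{z_i=0\}$, the bounds follow. The case of $w_i$ is the same.
\end{proof}

\subsection{Surgery along the singular set}

We remove $\Sigma$ by a surgery on $Q\times S^2$, using warping functions of the kind introduced by Sha--Yang \cite{SY}. Let $f$ solve
$$f''=\tfrac14f^{-3/2},\qquad f(0)=1,\qquad f'(0)=0.$$
Then $f'^2=1-f^{-1/2}$. The function $u=4f'$ is odd and has $u'=f^{-3/2}$. Therefore
$$g_0=dr^2+f^2g_{S^2}+u^2g_{S^2}$$
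is a smooth metric on $S^2\times\R^3$. In the radial direction and along the first sphere, its Ricci curvature is $\frac14f^{-5/2}$. Along the second sphere it is
$$\frac1{16}\sum_{j=0}^5f^{-j/2}-\frac18f^{-5/2}\ge\frac1{16}.$$
A direct computation also gives
$$-\Delta f^{-1/2}=\big(\tfrac14+\tfrac18f^{-1/2}\big)f^{-5/2},\qquad |\Hess f^{-1/2}|\le Cf^{-5/2}.$$
So for a small fixed $\kappa>0$, the warped product
\begin{equation}\label{model}
g_1=g_0+(1+\kappa f^{-1/2})^2g_{\R^{2m+1}}\quad\text{satisfies}\quad\Ric\ge cf^{-5/2}.
\end{equation}

Fix $c_1>0$ such that $\{\rho\le c_1/k\}$ is a tubular neighborhood of $\Sigma$. On it, let $g_\Sigma$ be the pullback of the metric of $\Sigma$ by the nearest point projection. Put
$$\ell=c_2k^{-5},\qquad y=(\ell/\rho)^{1/2},\qquad \zeta=\chi(k\rho/c_1),$$
where $c_2>0$ is small. On $\{\rho\ge\ell\}\times S^2$, define
$$g'=g_Q+\zeta\Big(\frac{y}{1-y}\,d\rho^2+\big((1+\kappa y)^2-1\big)g_\Sigma\Big)+16\ell^2(1-\zeta y)\,g_{S^2},$$
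and collapse the spheres over $\{\rho=\ell\}$. Call the resulting closed manifold $Q'$, and let $\pi:Q'\to Q\setminus\Sigma$ be the projection.

In Fermi coordinates, $g_Q=g_\Sigma+|dx|^2+e$. The tensor $e$ is $O(\rho)$, and its derivatives are bounded independently of $k$. Where $\zeta=1$, substituting $\rho=\ell f(r)$ gives
$$g'=\ell^2g_0+(1+\kappa f^{-1/2})^2g_\Sigma+\pi^*e.$$
Thus $g'$ is a smooth metric. The group $(\Z/k)^{2m}$ acts freely and isometrically on $Q'$, and $\vol Q'\ge c\ell^2$.

\begin{lem}\label{surgery}
For small $c_2$ and large $k$, the metric $g'$ satisfies
$$\Ric\ge c\mu,\qquad\text{where }\mu=1+\ell^{1/2}\rho^{-5/2}.$$
Moreover, $\pi^*\Phi$ satisfies the bounds in Lemma \ref{bundle} with respect to $g'$.
\end{lem}

\begin{proof}
\textit{Case 1. $\rho\le2\ell$.} As $k\to\infty$, the metrics $\ell^{-2}g'$ converge smoothly to $g_1$, uniformly in the base point. So $\Ric\ge c\ell^{-2}$.

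\textit{Case 2. $2\ell\le\rho\le c_1/2k$.} Write $g'=\hat g+\hat u^2g_{S^2}$. The mixed Ricci terms vanish. The horizontal part is $\Ric_{\hat g}-2\Hess\hat u/\hat u$. It is a smooth function of the $2$-jet of $\hat g$ and the first two derivatives of $\log\hat u$.

Use Fermi coordinates based on normal coordinates of $\Sigma$, rescaled by $\rho^{-1}$. These data then differ from the flat ones by three terms: one of size $O(\rho)$ from $g_Q$, one of size $O(y)$ from the model $\ell^2g_1$, and a remainder $O(\rho y)$. Since $y\le2^{-1/2}$, the metrics involved are uniformly nondegenerate. Apply Taylor's theorem and scale back. On horizontal vectors, we obtain
$$\Ric_{g'}=\Ric_{g_Q}+\Ric_{\ell^2g_1}+O(y/\rho).$$
By \eqref{model}, the middle term is at least $cy/\rho^2=c\ell^{1/2}\rho^{-5/2}$. It absorbs the error because $\rho\le c_1/k$. The vertical Ricci curvature differs by $O(y/\rho)$ from its value in the model, which is at least $c\ell^{-2}$.

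\textit{Case 3. $\rho\ge c_1/2k$.} Here $\hat g-g_Q$ and $\log(\hat u/4\ell)$ have $C^2$ norm at most $C\ell^{1/2}k^{5/2}=Cc_2^{1/2}$, with $C$ independent of $c_2$. Also $\mu\le1+Cc_2^{1/2}$. For small $c_2$, the bound follows from $\Ric_{g_Q}>0$.

These three descriptions of $g'$ also give $|d\pi|\le C$ and $|\nabla d\pi|\le C/\hat\rho$. The bounds on $\pi^*\Phi$ follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closed_ex}]
Let $P_k=\pi^*E\times_{S^1}S^3$, where $S^1$ acts on $S^3$ by Hopf rotations. A noncentral element of $F_k$ has no fixed point on $Q'$. A nontrivial central element has no fixed point on any fiber. So $F_k$ acts freely on $P_k$.

Give $P_k$ the connection metric with totally geodesic round fibers of radius $t=c_3\ell$. This metric is $F_k$-invariant. For a unit horizontal vector $X$ and a unit vertical vector $U$, O'Neill's formulas \cite[9.36, 9.59]{Besse} and Lemma \ref{surgery} give
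$$\Ric(U,U)\ge2t^{-2},\quad \Ric(X,X)\ge c\mu-Ct^2\hat\rho^{-4},\quad |\Ric(X,U)|\le Ct\hat\rho^{-3}.$$
Since $\hat\rho\ge\ell$, we have $\ell^4\hat\rho^{-6}\le\ell^2\hat\rho^{-4}\le\mu$. So for small $c_3$, we get $\Ric\ge c$ on $P_k$. Finally, $\vol P_k\ge c\ell^2t^3\ge ck^{-25}$.
\end{proof}

\subsection{Euclidean volume growth}

\begin{proof}[Proof of Theorem B]
Let $m=\lfloor n/2\rfloor-6$, so that $m\ge(n-13)/2$. Put $d=2m+9$ and
$$\lambda=\frac1{d+2},\quad w=\sqrt{1+r^2},\quad f=\lambda r+(1-\lambda)\arctan r,\quad h=w+\frac2\lambda.$$
On $\R^3\times P_k$, consider the smooth complete metric
$$dr^2+f^2g_{S^2}+\epsilon^2h^2g_{P_k}.$$
Since $\arctan r\le2r/w$, we have $f\le\lambda rh/w$. Hence
$$-\frac{f''}{f}\ge2(d+1)\frac{h''}{h},\qquad \frac{1-f'^2}{f}\ge(d+1)\frac{h'}{h}.$$
It follows that the Ricci curvatures in the radial direction and along $S^2$,
$$-2\frac{f''}{f}-d\frac{h''}{h}\qquad\text{and}\qquad-\frac{f''}{f}+\frac{1-f'^2}{f^2}-d\frac{f'h'}{fh},$$
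are positive. Along $P_k$, the Ricci curvature is at least $h^{-2}(c\epsilon^{-2}-C)$, because $hh''$, $h'$ and $hh'f'/f$ are bounded. So $\Ric>0$ for some $\epsilon$ independent of $k$.

This metric has Euclidean volume growth of constant
$$\frac{4\pi\lambda^2\epsilon^d\vol P_k}{\vol S^{d+2}}\ge c_4k^{-25}.$$
Let $M=\R^3\times(P_k/F_k)$ with the quotient metric, multiplied by a line if $n$ is odd. The volume growth constant of $\widetilde M$ is also at least $c_4k^{-25}$. The group $\pi_1(M)=\pi_1(P_k/F_k)$ is finite by Myers' theorem, and it maps onto $F_k$. So each of its abelian subgroups has index at least $k^m$.

For small $L$, take $k=\lfloor(c_4/L)^{1/25}\rfloor$. Then
$$k^m\ge cL^{-m/25}\ge cL^{-(n-13)/50}.$$
For the remaining values of $L$, take $M=\R^n$ and decrease $c(n)$.
\end{proof}

\end{document}
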